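\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{thm}{1em}{3pt}{\itshape}{}{\bf}{. ---}{0.5em}{}
\newtheoremstyle{dfn}{1em}{3pt}{}{}{\bf}{. ---}{0.5em}{}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\theoremstyle{dfn}
\newtheorem{dfn}[subsubsection]{Definition}
\newtheorem*{rem*}{Remark}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{subsubsection}%
\textbf{\thesubsubsection.}\ }

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
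\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Real groups of Hodge type and rigid local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_\RR$ be a non-compact adjoint simple real group with a compact
maximal torus. We construct a rigid local system on the projective line
minus three points whose monodromy is a Zariski dense subgroup of
$G_\RR$. Using a theorem of F\ae rgeman, we conclude that an adjoint
semisimple real group without compact factors is the monodromy group of
a local system of geometric origin if and only if it is of Hodge type.
This includes $F_{4(-20)}$, $E_{6(-14)}$, $E_{7(-5)}$, $E_{7(-25)}$ and
$E_{8(-24)}$. The local systems are obtained by successive deformations
along a chain of Levi subgroups, carried out inside the given real form.
\end{abstract}

\setcounter{tocdepth}{2}
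\tableofcontents

\section*{Introduction}

Hodge theory restricts the real Lie groups which can arise from the
monodromy of a family of algebraic varieties. The Weil operator gives
such a group an inner Cartan involution, so that the group has a compact
maximal torus. Simpson \cite[\S4]{Si} called these groups \emph{of Hodge
type}. Whether all of them come from geometry is the archimedean part of
a well-known inverse problem. Serre \cite{Se} raised that problem for the
motivic Galois groups of type $G_2$ and $E_8$, and it arises again for
each group in the classification of abstract Mumford--Tate groups
\cite{GGK}, \cite{Pa}, \cite{Mi}.

In this article we show that, for adjoint semisimple groups without
compact factors, being of Hodge type is the only restriction.

We begin with the case of a simple group. Let $G_\RR$ be a non-compact
adjoint simple real group of Hodge type, let $G$ be its
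complexification, and put $\mf g=\Lie G$. Our main result (Theorem
\ref{main}) provides three elements $g_0,g_1,g_\infty$ of $G_\RR$ with
product $1$, generating a Zariski dense subgroup of $G$, such that $g_0$
and $g_\infty$ have finite order, $g_1$ is unipotent, and
\begin{equation}\label{R}\tag{R}
 \dim\mf g^{g_0}+\dim\mf g^{g_1}+\dim\mf g^{g_\infty}=\dim\mf g .
\end{equation}
The relation \eqref{R} means that the corresponding local system on
$\PP^1\setminus\{0,1,\infty\}$ is cohomologically rigid. By F\ae rgeman's
extension \cite{Fa} of a theorem of Katz \cite{Ka}, it is then of
geometric origin. In particular $\Lie G_\RR$ is a simple factor of the
real Mumford--Tate Lie algebra of some smooth projective variety
(Corollary \ref{MT}).

Many classical groups were already available from abelian varieties and
from the hypergeometric equations of Beukers and Heckman \cite{BH}. See
also \cite[Theorem 1.3]{BBU} for orthogonal groups attached to surfaces.
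For the exceptional types, Dettweiler and Reiter \cite{DR} constructed
motives of type $G_2$, and Yun \cite{Yu} treated $G_2$, $E_7$ and $E_8$.
Rigid triples in $F_4$ were studied in \cite{GLY}, and compatible systems
of type $E_6$ were found in \cite{E6}. The triples of \cite{DR},
\cite{Yu} and \cite{GLY} contain a regular unipotent element, and a real
form containing such an element is quasi-split. Five exceptional groups
of Hodge type are neither compact nor quasi-split:
\[
 F_{4(-20)},\qquad E_{6(-14)},\qquad E_{7(-5)},\qquad E_{7(-25)},\qquad
 E_{8(-24)}.
\]
We know of no realization of these groups in the literature.

Usually one first constructs a rigid local system over $\CC$ and then
determines its real form. We proceed in the opposite order. The real
form is fixed from the start, and every step is an application of the
real implicit function theorem. The proof has three ingredients:
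(1) an explicit triple in a Levi subgroup of type $A$; (2) an extension
theorem, which deforms a triple that is dense in a Levi subgroup into one
that is dense in a Levi subgroup with one more simple root; (3) a choice
of conjugacy classes for which the extension theorem applies at each
step, and for which \eqref{R} holds at the end.

The first ingredient is a hypergeometric triple close to a diagonal one.
The second is the main point. Its hypotheses only involve counting roots
and do not mention the real form, which is why all real forms can be
treated together. For the third, we take $g_1$ to be a root element. In
types $E_6$, $E_7$, $E_8$ we take for $g_0$ the element on which every
simple root has the value $e^{2\pi i/5}$. The element $g_\infty$ is then
regular in types $E_6$ and $E_7$. In type $E_8$ it has to lie on one root
hypersurface, and this requires an additional argument.

Deforming reducible tuples into irreducible ones is a standard method in
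the Deligne--Simpson problem for $\mathrm{GL}_n$, cf.\ \cite{Kv}.
Deformations of surface group representations to Zariski dense ones
inside a real group were studied by Kim and Pansu \cite{KP}. Data closely
related to our classes in types $E_6$ and $E_7$ occur among the
``free-field fixtures'' of the physics literature, cf.\ \cite{CDT} for
$E_6$. We use no result from these works.

Let us also say what is not proved here. We do not treat the compact real
forms. We do not control the field of traces, so that the $\QQ$-simple
Mumford--Tate groups which we obtain have in general other real factors
besides $G_\RR$. Finally, we prescribe the real group but not the Hodge
numbers.

\bigskip
The article has five sections. The first one recalls rigidity and
geometric origin. In the second we introduce realizable pairs and prove
the extension theorem. The third section deals with the classical groups
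and the fourth with the exceptional groups, $E_8$ being treated in
\S\ref{secE8}. The main theorem and its corollaries are stated and proved
in the last section.

\subsection*{Conventions and Notation}

\para\label{real}
We denote by $G$ a connected complex algebraic group whose Lie algebra
$\mf g$ is simple. We fix a compact real form of $G$, its conjugation
$\sigma_c$, and a maximal torus $T$ of this compact form. Roots are
characters of $T$, written additively. For a root $\gamma$, we denote by
$E_\gamma$ a root vector and by $\mathcal O_\gamma$ its $G$-orbit.

Let $\theta\in T$ be a non-central element such that
$\gamma(\theta)=\pm1$ for every root $\gamma$, and put
$\sigma=\mathrm{Int}(\theta)\circ\sigma_c$. An index $\RR$ denotes the
fixed points of $\sigma$. The algebras $\mf g_\RR$ obtained in this way
are exactly the non-compact simple real Lie algebras having a compact
Cartan subalgebra \cite[Ch.~VI]{Kn}. The conjugation $\sigma$ fixes $T$
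and exchanges $\CC E_\gamma$ and $\CC E_{-\gamma}$.

A root $\gamma$ is \emph{non-compact} if $\gamma(\theta)=-1$. Since the
short roots generate the root lattice, there is always a non-compact
short root. (If there is only one root length, all roots are short.)
Conjugating $\theta$ by the Weyl group, we may therefore assume that any
given short root is non-compact.

\para\label{levi}
We fix a base of the root system. For the exceptional types it is
numbered as in \cite{Bo}. By a \emph{Levi subgroup} we mean the standard
Levi subgroup $M\supset T$ attached to a non-empty \emph{connected} set
of simple roots. It is stable under $\sigma$. We denote by $M'$ its
derived group, by $\mf m'$ the simple Lie algebra $\Lie M'$, and by $T_M$
the torus $T\cap M'$.

\para
For $x\in T$, we denote by $\nu_M(x)$ the number of positive roots of $M$
which are trivial on $x$. Thus $\dim\mf g^x=\rk G+2\nu_G(x)$.

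\section{Rigid local systems}

We collect here the facts which relate triples in $G$ to algebraic
geometry. They will only be used in \S\ref{secmain}.

\subsection{Cohomological rigidity}

\para\label{euler}
Let $j\colon U=\PP^1(\CC)\setminus\{0,1,\infty\}\hookrightarrow\PP^1(\CC)$.
A triple $(g_0,g_1,g_\infty)$ in $G$ with product $1$ defines a
homomorphism $\rho\colon\pi_1(U)\to G$, and hence a local system
$\ad\rho$ with fiber $\mf g$. One says that $\rho$ is
\emph{cohomologically rigid} if $H^1(\PP^1,j_*\ad\rho)=0$.

\begin{lem*}
Assume that the image of $\rho$ is Zariski dense. Then $\rho$ is
cohomologically rigid if and only if \eqref{R} holds.
\end{lem*}
\begin{proof}
By density, $\ad\rho$ has neither invariants nor coinvariants, so
$j_*\ad\rho$ has no cohomology in degrees $0$ and $2$. Its Euler
characteristic is $\chi(U)\dim\mf g+\sum_i\dim\mf g^{g_i}$, and
$\chi(U)=-1$.
\end{proof}

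\subsection{Geometric origin}

\para\label{faer}
Let $U$ be a smooth connected complex curve and $H$ a connected
semisimple complex group. A homomorphism $\rho\colon\pi_1(U)\to H$ is
\emph{of geometric origin} if the following holds. For every irreducible
algebraic representation of $H$, the associated local system is, over
some dense Zariski open subset $U'$ of $U$, a direct summand of
$R^if_*\CC$ for some $i$ and some smooth projective morphism
$f\colon X\to U'$.

F\ae rgeman proved that an irreducible rigid local system on a curve,
with reductive structure group, quasi-unipotent local monodromies and
abelianization of finite order, is of geometric origin. We need the
following special case.

\begin{thm*}[{\cite{Fa}}]
Let $\rho\colon\pi_1(\PP^1\setminus\{0,1,\infty\})\to G$ be
cohomologically rigid, with Zariski dense image and quasi-unipotent local
monodromies. Then $\rho$ is of geometric origin.
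\end{thm*}

\begin{lem}\label{toMT}
Let $H_\RR$ be an adjoint semisimple real group, and let
$\rho\colon\pi_1(U)\to H_\RR$ be of geometric origin with Zariski dense
image. Let $\mf h$ be a simple ideal of $\Lie H_\RR$. Then there are a
smooth projective complex variety $Z$ and an integer $i$ such that
$\mf h$ is isomorphic to an ideal of
$\Lie\mathrm{MT}(H^i(Z,\QQ))\otimes\RR$. In particular $\mf h$ has a
compact Cartan subalgebra.
\end{lem}
\begin{proof}
The real representation $\mf h$ of $\pi_1(U)$ is irreducible. Choose
$f\colon X\to U'$ such that a constituent of $\mf h\otimes\CC$ is a
direct summand of $R^if_*\CC$. Then $\mf h$ embeds in $R^if_*\RR$. By
density, $\mf h$ is a quotient of the real Lie algebra of the algebraic
monodromy group of $R^if_*\QQ$. For a very general fiber $Z$, the identity
component of this group is normal in the derived Mumford--Tate group
\cite[Theorem 1]{An}. This gives the first assertion. The second follows
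since the Weil operator induces an inner Cartan involution on each simple
ideal.
\end{proof}

\section{Realizable pairs}

This section contains the deformation arguments. We look for triples of
the form $(t,u,(tu)^{-1})$, where $t\in T$, the element $u$ is unipotent,
and $tu$ is conjugate to an element $s$ of $T$. We fix a non-compact root
$\alpha$, and all Levi subgroups are assumed to have $\alpha$ as a root.

\subsection{Definition and openness}

\begin{dfn}\label{defreal}
Let $M$ be a Levi subgroup. A pair $(s,t)\in T\times T$ is
\emph{$M$-realizable} if there is $Y\in\mf m'_\RR$, conjugate to
$E_\alpha$ under $M$, such that:

(i) $t\exp Y$ is conjugate to $s$ under $M_\RR$;

(ii) the elements $\Ad(t)^kY$, $k\in\ZZ$, generate the complex Lie
algebra $\mf m'$.

\noindent
A $G$-realizable pair is called a \emph{rigid pair} if moreover
$\dim\mf g^s+\dim\mf g^t=\dim\mathcal O_\alpha$.
\end{dfn}

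If $(s,t)$ is $M$-realizable then $st^{-1}\in T_M$, and $(sz,tz)$ is
$M$-realizable for every $z\in T$ central in $M$. Condition (ii) is open
in $(t,Y)$, since it says that finitely many iterated brackets span
$\mf m'$.

\begin{lem}\label{open}
The $M$-realizable pairs form an open subset of
$\{(s,t)\in T\times T\mid st^{-1}\in T_M\}$.
\end{lem}
\begin{proof}
Let $(s,t)$ be realized by $Y$. Put $u=\exp Y$, and write
$s_0=tu=msm^{-1}$ with $m\in M_\RR$. For $(s',t')$ with
$s't'^{-1}\in T_M$, consider the map
\begin{equation}\label{Psi}
 \Psi_{s',t'}\colon M'_\RR\times M'_\RR\to M'_\RR,\qquad
 (g,h)\mapsto (gms'm^{-1}g^{-1})^{-1}\cdot t'\cdot huh^{-1}.
\end{equation}
We have $\Psi_{s,t}(1,1)=1$, and the differential at this point is
\begin{equation}\label{dPsi}
 (x,y)\mapsto(1-\Ad s_0^{-1})x+(\Ad u^{-1}-1)y .
\end{equation}
A vector orthogonal to the image for the Killing form is fixed by $s_0$
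and $u$. It is then fixed by $t$ and commutes with $Y$, so it is zero by
(ii). Hence $\Psi_{s,t}$ is a submersion at $(1,1)$. For $(s',t')$ close
to $(s,t)$, the equation $\Psi_{s',t'}(g,h)=1$ therefore has a solution
close to $(1,1)$. The element $\Ad(h)Y$ realizes $(s',t')$.
\end{proof}

\subsection{Levi subgroups of type $A$}

\para\label{typeA}
Suppose that $M$ is of type $A_{n-1}$, $n\geq2$. Then $M'$ is a quotient
of $\mathrm{SL}_n$, and we use diagonal matrices to denote their images
in $T_M$. Write the roots of $M$ as $f_a-f_b$, and choose signs
$\epsilon_1,\dots,\epsilon_n$ such that
$(f_a-f_b)(\theta)=\epsilon_a\epsilon_b$. Both signs occur, since
$\alpha$ is non-compact. The real form induced on $\mathrm{SL}_n$ is the
special unitary group of $\sum\epsilon_a|x_a|^2$.

Let $\mathcal C$ be the set of $c\in\RR^n$ such that $\sum c_a=0$, such
that $\epsilon_ac_a>0$ for all $a$, and such that the $n(n-1)$
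differences $c_a-c_b$, $a\neq b$, are pairwise distinct. It is a
non-empty cone.

\begin{lem*}
Let $t\in T$ with $\nu_M(t)=0$. For $c\in\mathcal C$ small enough, there
is $\xi(c)\in\RR^n$ of sum zero, depending continuously on $c$, such that
$\xi(c)=c+O(|c|^2)$ and such that
\[
 s(c):=t\cdot\diag\bigl(e^{i\xi_1(c)},\dots,e^{i\xi_n(c)}\bigr)
\]
forms an $M$-realizable pair $(s(c),t)$. Moreover $\nu_M(s(c))=0$.
\end{lem*}
\begin{proof}
Multiplying by a central element of $M$, we may assume that
$t=\diag(t_1,\dots,t_n)$, where the $t_a$ are distinct. Let $Y$ be the
matrix with entries $Y_{ab}=i\,\epsilon_b|c_ac_b|^{1/2}$. It belongs to
$\mf m'_\RR$ and has rank one and trace zero, so it is conjugate to
$E_\alpha$. Its diagonal entries are the $ic_a$, and all its entries are
$O(|c|)$.

Since $t$ is regular, the conjugates of the compact torus cover a
neighborhood of $t$ in the real group. So $t\exp Y=t(1+Y)$ is conjugate
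to an element of this torus close to $t$. Its eigenvalues are simple, and
equal to $t_a(1+ic_a+O(|c|^2))$. This defines $\xi(c)$, and proves
\ref{defreal} (i) and the last assertion.

The Lie algebra generated by the $\Ad(t)^kY$ is stable under $\Ad(t)$.
It thus contains the $t$-invariant component $i\diag(c)$ of $Y$. The
adjoint action of $\diag(c)$ has distinct non-zero eigenvalues on the
root spaces, and no entry of $Y$ vanishes. Hence this Lie algebra
contains all the root spaces, which proves \ref{defreal} (ii).
\end{proof}

\subsection{Extension theorem}

\para\label{adjacent}
Let $M\subset N$ be Levi subgroups such that $N$ has exactly one simple
root $\lambda_-$ which is not a root of $M$. We grade
$\mf n'=\bigoplus_jV_j$ by the coefficient of $\lambda_-$. Then
$V_0=\mf m'\oplus\mf z$, where $\mf z$ is the line orthogonal to $\mf m'$
in the Cartan subalgebra of $\mf n'$. The $\mf m'$-module $V_1$ is
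irreducible with lowest root $\lambda_-$, and it is non-trivial because
the diagram of $N$ is connected. Let $\lambda_+$ be its highest root. The
module $V_{-1}=\sigma(V_1)$ has highest root $-\lambda_-$. We put
\[
 \delta=\lambda_++\lambda_-,\qquad
 d=\text{rank of $\ad E_\alpha$ on $V_1$}.
\]
By the representation theory of $\mf{sl}_2$, the integer $d$ is the
number of roots $\gamma$ of $V_1$ with
$\langle\gamma,\alpha^\vee\rangle\notin\{0,1\}$. For $t\in T$ we consider
the condition
\begin{equation}\label{H}\tag{H}
 \text{$\delta$ is non-trivial on $T_M$,\quad or\quad $\delta(t)\neq1$.}
\end{equation}
The first alternative means that the $\mf m'$-module $V_1$ is not
self-dual.

\begin{lem*}
Assume \eqref{H}.

(i) There is no isomorphism $V_1\cong V_{-1}$ commuting with $\mf m'$ and
$t$.

(ii) No root of $N$ is trivial on both $T_M$ and $t$.
\end{lem*}
\begin{proof}
An isomorphism as in (i) would match the highest weight lines. Then
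$\lambda_+$ and $-\lambda_-$ would agree on $T_M$ and on $t$, against
\eqref{H}. Let us see (ii). Such a root $\eta$ is orthogonal to the roots
of $M$. The reflection in $\eta$ thus fixes these roots and reverses the
grading, so it sends $\lambda_+$ to $-\lambda_-$. Hence
$\delta\in\ZZ\eta$, which again contradicts \eqref{H}.
\end{proof}

\begin{thm}[Extension theorem]\label{ext}
In the situation of {\normalfont\ref{adjacent}}, let $(s,t)$ be an
$M$-realizable pair satisfying \eqref{H} and
\begin{equation}\label{ineq}
 \dim V_1^s+\dim V_1^t<d .
\end{equation}
Let $A$ be a subtorus of $T_N$ which is not contained in $T_M$. Then
there are elements $a\in A$, arbitrarily close to $1$, such that $(sa,t)$
is $N$-realizable.
\end{thm}
\begin{proof}
We keep the notation $Y$, $u$, $s_0$, $m$ of the proof of Lemma
\ref{open}. Define
\[
 \Psi\colon A\times N'_\RR\times N'_\RR\to N'_\RR
\]
by the formula \eqref{Psi} with $(s',t')=(sa,t)$.

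First, let us show that $\Psi$ is a submersion at $(1,1,1)$. Its
differential in the last two variables is \eqref{dPsi}. The orthogonal of
the image of \eqref{dPsi} in $\mf n'$ is the centralizer of $\mf m'$ and
$t$. This centralizer is stable under $T$, and it contains no root space
by Lemma \ref{adjacent} (ii). It is therefore equal to $\mf z$. The
differential in the first variable is $-\Ad(m)$. Its image is not
orthogonal to $\mf z$, because $m$ fixes $\mf z$ and $A\not\subset T_M$.
Thus $\Psi^{-1}(1)$ is a manifold near $(1,1,1)$, with tangent space the
kernel of $d\Psi$.

Next, we choose a tangent vector. The subspace
\[
 W=\{y\in V_1\mid(\Ad u^{-1}-1)y\in(1-\Ad s_0^{-1})V_1\}
\]
has codimension at most $\dim V_1^{s_0}=\dim V_1^s$ in $V_1$. Since
$\ad Y$ has rank $d$ on $V_1$, we get from \eqref{ineq}
\[
 \dim[W,Y]\geq d-\dim V_1^s>\dim V_1^t .
\]
Hence there is $y_1\in W$ such that
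\begin{equation}\label{nontriv}
 v_1:=[y_1,Y]\notin[V_1^t,Y].
\end{equation}
By the definition of $W$, there is $x_1\in V_1$ such that $(0,x_1,y_1)$
is in the kernel of the complexification of $d\Psi$. Then
$(0,x_1+\sigma x_1,y_1+\sigma y_1)$ is a real vector in the kernel. Take
a smooth curve $(a_\varepsilon,g_\varepsilon,h_\varepsilon)$ in
$\Psi^{-1}(1)$ passing through $(1,1,1)$ with this velocity, and put
\[
 Y_\varepsilon=\Ad(h_\varepsilon)Y=Y+\varepsilon(v_1+\sigma v_1)
 +O(\varepsilon^2).
\]
By construction, $t\exp Y_\varepsilon$ is conjugate to $sa_\varepsilon$
under $N_\RR$.

It remains to show that the $\Ad(t)^kY_\varepsilon$ generate $\mf n'$ for
small $\varepsilon\neq0$. Let $\mf f$ be the free complex Lie algebra on
generators $X_k$, $k\in\ZZ$, and let $\tau$ be its automorphism
$X_k\mapsto X_{k+1}$. Define $\pi_\varepsilon\colon\mf f\to\mf n'$ by
$\pi_\varepsilon(X_k)=\Ad(t)^kY_\varepsilon$, and let $D$ be the
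derivative of $\pi_\varepsilon$ at $\varepsilon=0$. The image of $\pi_0$
is $\mf m'$, and we have
\[
 D[f,f']=[Df,\pi_0f']+[\pi_0f,Df'],\qquad D\circ\tau=\Ad(t)\circ D .
\]
It follows that $D$ takes its values in $V_1\oplus V_{-1}$, and that
$K:=D(\ker\pi_0)$ is stable under $\mf m'$ and $t$.

We claim that $K$ has a non-zero projection to $V_1$. Otherwise the
$V_1$-component of $D$ factors through a $t$-equivariant derivation
$\mf m'\to V_1$. By Whitehead's lemma this derivation is $x\mapsto[w,x]$
for some $w\in V_1$. The vector $w$ is unique because $V_1$ has no
$\mf m'$-invariants, so it is fixed by $t$. Evaluating at $X_0$ gives
$v_1=[w,Y]$, which contradicts \eqref{nontriv}. Applying $\sigma$ to
\eqref{nontriv}, we see in the same way that $K$ has a non-zero
projection to $V_{-1}$. By Lemma \ref{adjacent} (i), we conclude that
$K=V_1\oplus V_{-1}$.

Choose $f_1,\dots,f_r\in\ker\pi_0$ whose images under $D$ span
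$V_1\oplus V_{-1}$. The subalgebra generated by these images is
normalized by $V_0$ and $V_{\pm1}$. It is thus a non-zero ideal of
$\mf n'$, so it equals $\mf n'$. Since
$\varepsilon^{-1}\pi_\varepsilon(f_l)$ tends to $Df_l$, the elements
$\pi_\varepsilon(f_l)$ also generate $\mf n'$ for small
$\varepsilon\neq0$. So $\pi_\varepsilon$ is surjective, and the theorem
follows.
\end{proof}

\begin{cor}\label{step}
In the situation of {\normalfont\ref{adjacent}}, let $(s,t)$ be an
$M$-realizable pair satisfying \eqref{H} and $\dim V_1^t<d$. Then there
is an $N$-realizable pair $(s',t)$ with $\nu_N(s')=0$.
\end{cor}
\begin{proof}
By Lemma \ref{adjacent} (ii), no root of $N$ is identically $1$ on the
coset $tT_M$. By Lemma \ref{open}, we may move $s$ in this coset so that
$\nu_N(s)=0$. Now apply Theorem \ref{ext} with $A=T_N$.
\end{proof}

\section{Classical groups}

In this section and the next one, we construct a rigid pair for every
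real form. For the dimensions of the nilpotent orbits we refer to
\cite{CM}.

\subsection{Setup and first steps}

\para\label{An}
Let $G$ be of type $A_n$. Then $\dim\mathcal O_\alpha=2n$, and Lemma
\ref{typeA} gives a $G$-realizable pair of regular elements. This is a
rigid pair.

\para\label{setupcl}
Now let $G$ be $\mathrm{SO}_{2n+1}$ or $\mathrm{Sp}_{2n}$ with $n\geq2$,
or $\mathrm{SO}_{2n}$ with $n\geq4$. We write $x=(x_1,\dots,x_n)$ for the
elements of $T=U(1)^n$, and $e_1,\dots,e_n$ for the coordinate
characters. As simple roots we take the $e_{k+1}-e_k$, together with
$e_1$, $2e_1$ or $e_1+e_2$ according to the type. By \ref{real}, we may
assume that the root $\alpha$ in the following table is non-compact.
\[
\begin{array}{c|c|c|c|c}
 \text{type}&\alpha&k_0&\kappa&\dim\mathcal O_\alpha\\\hline
 B_n&e_1&1&1&4n-2\\
 C_n&e_2-e_1&2&1&4n-2\\
 D_n&e_2-e_1&3&3&4n-6
\end{array}
\]
For $k_0\leq k\leq n$, let $M_k$ be the Levi subgroup whose roots involve
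only $e_1,\dots,e_k$, and write $\nu_k=\nu_{M_k}$. The torus $T_{M_k}$ is
that of the first $k$ coordinates. By the table, a $G$-realizable pair is
rigid exactly when $\nu_n(s)+\nu_n(t)=n-\kappa$.

\begin{lem*}
There is an $M_{k_0}$-realizable pair $(s,t)$ with $\nu_{k_0}(s)=0$ and
$\nu_{k_0}(t)=k_0-\kappa$.
\end{lem*}
\begin{proof}
In types $B$ and $D$, the group $M_{k_0}$ is of type $A_1$ or $A_3$, and
we apply Lemma \ref{typeA}. In type $C$, choose $t$ with $t_1=1$ and
$t_2\neq\pm1$. Lemma \ref{typeA} applies to the Levi subgroup $M$ with
roots $\pm\alpha$. For $M\subset M_2$, the roots of $V_1$ are $2e_1$,
$e_1+e_2$ and $2e_2$. We have $d=2$, $\dim V_1^t=1$ and
$\delta(t)=t_2^2\neq1$. We conclude by Corollary \ref{step}.
\end{proof}

\subsection{Induction on the rank}

\begin{prop}\label{classical}
In types $B_n$, $C_n$ and $D_n$, a rigid pair exists.
\end{prop}
\begin{proof}
Let $(s,t)$ be an $M_k$-realizable pair, let $x$ be one of its two
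members, and let $j\leq k$. We say that the coordinate $x_j$ is
\emph{free} if no root of $M_k$ involving $e_j$ is trivial on $x$. We
prove by induction on $k$ that there is an $M_k$-realizable pair which
has a free coordinate and satisfies $\nu_k(s)+\nu_k(t)=k-\kappa$. The
case $k=k_0$ is Lemma \ref{setupcl}, and the case $k=n$ is the
proposition.

Let $(s,t)$ be such a pair for some $k<n$, with free coordinate $x_j$. By
Lemma \ref{open} we may move $x_j$ slightly, and this does not change
$\nu_k(x)$. So we may assume that $x_j\neq\pm1$, and that none of the
other $2k-1$ coordinates among $s_1,\dots,s_k,t_1,\dots,t_k$ equals
$x_j^{\pm1}$. Multiplying $s$ and $t$ by a central element of $M_k$, we
may also assume that $s_{k+1}=t_{k+1}=x_j$.

Consider $M_k\subset M_{k+1}$. The roots of $V_1$ are the
$e_{k+1}\pm e_l$ with $l\leq k$, together with $e_{k+1}$ in type $B$. In
all three types $d=2$ and $\delta=2e_{k+1}$, so \eqref{H} holds. Among
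the positive roots of $M_{k+1}$ which are not roots of $M_k$, only
$e_{k+1}-e_j$ is trivial on $x$, and none is trivial on the other member
of the pair. So \eqref{ineq} holds as well.

If $x$ is $t$, let $A$ be the circle of the $(k+1)$-th coordinate. If $x$
is $s$, let $A$ be the circle on which the $j$-th and $(k+1)$-th
coordinates are equal and the others are $1$. In both cases, every root
of $M_{k+1}$ which is trivial on $s$ is trivial on $A$. Theorem \ref{ext}
gives an $M_{k+1}$-realizable pair $(sa,t)$, where $a$ is so close to $1$
that the same roots of $M_{k+1}$ are trivial on $sa$ and on $s$. Hence
$\nu_{k+1}(sa)+\nu_{k+1}(t)=k+1-\kappa$. The $(k+1)$-th coordinate of
$sa$ is free in the first case, and that of $t$ is free in the second.
\end{proof}

\section{Exceptional groups}

For the exceptional groups the element $t$ is chosen once and for all,
and only $s$ moves along the chain of Levi subgroups. We take $G$ adjoint,
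so that $t$ is determined by the values of the simple roots.

\subsection{Types $G_2$ and $F_4$}

\begin{prop}\label{GF}
In types $G_2$ and $F_4$, a rigid pair exists.
\end{prop}
\begin{proof}
Let us begin with $G_2$. The long roots span a sublattice of index $3$ in
the root lattice, so one of them is non-compact. We may assume that it is
$\alpha=\alpha_2$. Define $t$ by $\alpha_1(t)=\alpha_2(t)=i$. The only
positive root which is trivial on $t$ is $3\alpha_1+\alpha_2$. Lemma
\ref{typeA} applies to the Levi subgroup $M$ with roots $\pm\alpha_2$.
For $M\subset G$, the roots of $V_1$ are $\alpha_1$ and
$\alpha_1+\alpha_2$. So $d=1$, $V_1^t=0$ and $\delta(t)=-i$. Corollary
\ref{step} gives a $G$-realizable pair with
$\dim\mf g^s+\dim\mf g^t=2+4=\dim\mathcal O_\alpha$.

In type $F_4$, we may assume that the short root $\alpha=\alpha_3$ is
non-compact. Then $\dim\mathcal O_\alpha=22$. Define $t$ by
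$\alpha_1(t)=\alpha_2(t)=1$ and $\alpha_3(t)=\alpha_4(t)=i$. Writing a
root by its four coefficients, the positive roots trivial on $t$ are
\[
 0100,\quad 0122;\qquad 1000,\quad 1100,\quad 1122,\quad 1222,\quad 1231.
\]
Thus $\dim\mf g^t=18$. Let $M$ be the Levi subgroup of type $A_2$ with
simple roots $\alpha_3,\alpha_4$, and let $N$ be that of type $C_3$ with
simple roots $\alpha_2,\alpha_3,\alpha_4$. We have $\nu_M(t)=0$, so Lemma
\ref{typeA} applies to $M$.

Write $\alpha_4=f_1-f_2$, $\alpha_3=f_2-f_3$ and $\alpha_2=2f_3$. For
$M\subset N$, the roots of $V_1$ are the $f_a+f_b$ with $a\leq b$. This
module is not self-dual, and $\dim V_1^t=2<3=d$. For $N\subset G$, the
module $V_1$ has the fourteen weights $\pm f_1\pm f_2\pm f_3$ and
$\pm f_a$, and $\dim V_1^t=5<6=d$. In this step $\delta$ is the highest
root $2342$, and $\delta(t)=-1$. Applying Corollary \ref{step} twice, we
get a $G$-realizable pair with $\dim\mf g^s+\dim\mf g^t=4+18=22$.
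\end{proof}

\subsection{Types $E_6$ and $E_7$}

\para\label{chain}
Let $G$ be of type $E_n$, with $n=6,7,8$. Put $\zeta=e^{2\pi i/5}$, and
define $t$ by $\alpha_k(t)=\zeta$ for all $k$. A root is trivial on $t$
exactly when its height is divisible by $5$. For $4\leq k\leq n$, let
$M_k$ be the Levi subgroup with simple roots $\alpha_1,\dots,\alpha_k$.
We assume that the non-compact root $\alpha$ is a root of $M_4$, as we
may by \ref{real}.

The number of positive roots of height $h$ is the number of exponents
which are at least $h$, cf.\ \cite{Ko}. Hence $\nu_{M_k}(t)$ is the sum
of the $\lfloor e/5\rfloor$ over the exponents $e$ of $M_k$. This gives
the following table, whose last three columns refer to
$M_{k-1}\subset M_k$.
\[
\begin{array}{c|c|l|c|c|c|c}
 k&M_k&\text{exponents}&\nu_{M_k}(t)&\dim V_1&\dim V_1^t&d\\\hline
 4&A_4&1,2,3,4&0&&&\\
 5&D_5&1,3,4,5,7&2&10&2&3\\
 6&E_6&1,4,5,7,8,11&5&16&3&4\\
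 7&E_7&1,5,7,9,11,13,17&10&27&5&6\\
 8&E_8&1,7,11,13,17,19,23,29&20&56&10&12
\end{array}
\]
In each row $V_1$ is minuscule, and $d$ is the number of its weights
which pair to $-1$ with $\alpha^\vee$. The modules of dimension $10$,
$16$ and $27$ are not self-dual. For $k=8$, the character $\delta$ is the
highest root $\tilde\alpha$, which has height $29$. So \eqref{H} holds at
every step.

\begin{prop}\label{E67}
In types $E_6$ and $E_7$, a rigid pair exists.
\end{prop}
\begin{proof}
Apply Lemma \ref{typeA} to $M_4$, and then Corollary \ref{step} along the
chain. We get a $G$-realizable pair $(s,t)$ with $s$ regular. The sum
$\dim\mf g^s+\dim\mf g^t$ is $6+16=22$ in type $E_6$, and $7+27=34$ in
type $E_7$. These are the dimensions of the minimal nilpotent orbits.
\end{proof}

\subsection{Type $E_8$}\label{secE8}

\para\label{setupE8}
We keep the notation of \ref{chain}. Here $\dim\mathcal O_\alpha=58$ and
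$\dim\mf g^t=48$, so we need $\nu_G(s)=1$. We will impose the condition
$\beta(s)=1$ from the first step on, where
\[
 \beta=\alpha_4+\alpha_5+\alpha_6+\alpha_7+\alpha_8 .
\]
Note that $\beta(t)=1$, and that $\beta$ is not a root of $M_7$. Write
the simple roots of $M_4$ as
\[
 \alpha_1=f_1-f_2,\quad\alpha_3=f_2-f_3,\quad\alpha_4=f_3-f_4,\quad
 \alpha_2=f_4-f_5 .
\]
Their inner products with $\beta$ are $0,-1,1,-1$. Thus the restriction
of $\beta$ to $T_{M_4}$ is $f_3+f_5$. For $4\leq k\leq8$, let $A_k$ be
the identity component of the kernel of $\beta$ in $T_{M_k}$.

There are two non-compact real forms. We take $\theta=\alpha_5^\vee(-1)$,
whose centralizer has type $E_7+A_1$, for $E_{8(-24)}$. We take
$\theta=\alpha_5^\vee(-1)\alpha_7^\vee(-1)$, whose centralizer has type
$D_8$, for $E_{8(8)}$. In both cases $\alpha=\alpha_4$ is non-compact,
and the signs of \ref{typeA} for $M_4$ are $(+,+,+,-,-)$.

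\begin{lem}\label{startE8}
There is an $M_4$-realizable pair $(s,t)$ with $\beta(s)=1$.
\end{lem}
\begin{proof}
For $|x|\leq1/10$, put $c(x)=(1-x,\,3,\,20+x,\,-4,\,-20)$. The positive
differences of the coordinates of $c(0)$ are $2$, $5$, $7$, $16$, $17$,
$19$, $21$, $23$, $24$, $40$. It follows that $c(x)\in\mathcal C$. For
small $r>0$, Lemma \ref{typeA} gives realizable pairs $(s(rc(x)),t)$ with
\[
 \beta\bigl(s(rc(x))\bigr)=e^{i(\xi_3+\xi_5)},\qquad
 \xi_3+\xi_5=rx+O(r^2).
\]
For $r$ small enough, the continuous function $\xi_3+\xi_5$ changes sign
between $x=-1/10$ and $x=1/10$, so it has a zero.
\end{proof}

\begin{lem}\label{genE8}
Let $4\leq k\leq8$, and let $s\in tT_{M_k}$ with $\beta(s)=1$. The only
roots of $G$ which are identically $1$ on $sA_k$ are $\pm\beta$.
\end{lem}
\begin{proof}
We normalize the roots to have squared length $2$. Let $\gamma$ be a root
which is identically $1$ on $sA_k$. It is trivial on $A_k$, so that
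$\gamma=q\beta$ on $\Lie T_{M_k}$ for some rational number $q$. No root
of $M_4$ is proportional to $f_3+f_5$ on $\Lie T_{M_4}$, so
$\gamma\neq\pm\alpha_4$. Pairing with $\alpha_4^\vee$, we get
$q\in\{0,1,-1\}$. The element $\eta=\gamma-q\beta$ of the root lattice is
trivial on $T_{M_k}$, and therefore
\[
 \eta(t)=\eta(s)=1 .
\]

We claim that $\eta$ is zero or a root. This is clear if $q=0$. Suppose
that $q=\pm1$. The weight $f_3+f_5$ has squared length $6/5$. So the
components of $\gamma$ and $q\beta$ orthogonal to the roots of $M_4$ have
squared length $4/5$. Their difference $\eta$ has squared length at most
$16/5<4$. Since the root lattice is even, the claim follows.

The roots orthogonal to those of $M_4$ form a system of type $A_4$ with
base $\alpha_6,\alpha_7,\alpha_8,-\tilde\alpha$. Each of these four roots
takes the value $\zeta$ on $t$, because $-29\equiv1\bmod5$. Hence no root
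of this system is trivial on $t$. We conclude that $\eta=0$.
\end{proof}

\begin{prop}\label{E8}
In type $E_8$, a rigid pair exists.
\end{prop}
\begin{proof}
We show by induction on $k$ that there is an $M_k$-realizable pair
$(s,t)$ such that $\pm\beta$ are exactly the roots of $G$ trivial on $s$.
It suffices to find an $M_k$-realizable pair with $\beta(s)=1$. Indeed,
we can then move $s$ slightly in $sA_k$, by Lemmas \ref{open} and
\ref{genE8}. The case $k=4$ thus follows from Lemma \ref{startE8}.

Assume the assertion for some $k\leq7$, and consider
$M_k\subset M_{k+1}$. For $k\leq6$ we have $V_1^s=0$. For $k=7$ we have
$\dim V_1^s=1$, and $1+10<12$. By the table in \ref{chain}, the
inequality \eqref{ineq} holds in every case. The torus $A_{k+1}$ has the
same dimension as $T_{M_k}$. The two tori are different, since $\beta$ is
non-trivial on $T_{M_k}$. So Theorem \ref{ext} applies with $A=A_{k+1}$,
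and it gives an $M_{k+1}$-realizable pair $(sa,t)$ with $\beta(sa)=1$.

For $k=8$ we obtain $\dim\mf g^s+\dim\mf g^t=10+48=58$.
\end{proof}

\section{Realization of the groups of Hodge type}\label{secmain}

We now turn the rigid pairs of the last two sections into local systems
of geometric origin.

\subsection{Statement of the main result}

\begin{thm}\label{main}
Let $G_\RR$ be a non-compact adjoint simple real group with a compact
maximal torus. There is a homomorphism
\[
 \rho\colon\pi_1(\PP^1(\CC)\setminus\{0,1,\infty\})\longrightarrow G_\RR
\]
with the following properties.

(i) The image of $\rho$ is Zariski dense.

(ii) The local monodromies at $0$ and $\infty$ have finite order, and
that at $1$ is unipotent.

(iii) The homomorphism $\rho$ is cohomologically rigid.

(iv) The homomorphism $\rho$ is of geometric origin.
\end{thm}

\begin{cor}\label{char}
Let $H_\RR$ be an adjoint semisimple real group without compact factors.
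The following conditions are equivalent.

(i) The group $H_\RR$ has a compact maximal torus.

(ii) There are a smooth complex curve $U$ and a homomorphism
$\pi_1(U)\to H_\RR$ of geometric origin with Zariski dense image.
\end{cor}

\begin{cor}\label{MT}
A non-compact simple real Lie algebra is isomorphic to an ideal of
$\Lie\mathrm{MT}(H^i(Z,\QQ))\otimes\RR$, for some smooth projective
complex variety $Z$ and some $i$, if and only if it has a compact Cartan
subalgebra.
\end{cor}

\subsection{Proof of the main result}

\para\emph{Proof of Theorem \ref{main}.}
We may work in any group with the given Lie algebra, and pass to the
adjoint group at the end. By \ref{An} and Propositions \ref{classical},
\ref{GF}, \ref{E67} and \ref{E8}, there is a rigid pair $(s,t)$.

For $x\in T$, let $T(x)$ be the common kernel of the roots which are
trivial on $x$. It is a closed subgroup of the compact torus $T$, so its
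torsion points are dense. Every element of $T(x)$ close enough to $x$ has
the same centralizer in $\mf g$ as $x$. By Lemma \ref{open} with $M=G$,
we may therefore assume that $s$ and $t$ have finite order.

Let $Y$ realize $(s,t)$, and put
\[
 g_0=t,\qquad g_1=\exp Y,\qquad g_\infty=(t\exp Y)^{-1}.
\]
These elements belong to $G_\RR$. Since $g_\infty$ is conjugate to
$s^{-1}$, we have (ii). The Zariski closure of the group which they
generate contains $\exp(\CC Y)$ and its conjugates by the powers of $t$.
Its Lie algebra is thus $\mf g$ by \ref{defreal} (ii), which gives (i).
We have $\dim\mf g^{g_1}=\dim\mf g-\dim\mathcal O_\alpha$, so the
equality defining a rigid pair is \eqref{R}. Lemma \ref{euler} gives
(iii), and Theorem \ref{faer} gives (iv).\qed

\para\emph{Proof of the corollaries.}
In Corollary \ref{MT}, the condition is necessary because of the Weil
operator, and it is sufficient by Theorem \ref{main} and Lemma
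\ref{toMT}. The same lemma shows that (ii) implies (i) in Corollary
\ref{char}.

Conversely, assume (i). Let $\rho_1,\dots,\rho_r$ be the homomorphisms
given by Theorem \ref{main} for the simple factors of $H_\RR$. Pull them
back by automorphisms of $\PP^1$ so that their singular sets
$S_1,\dots,S_r$ become disjoint. Let $\rho$ be their product on the
complement $U$ of these sets. The normal subgroup of $\pi_1(U)$ generated
by the loops around $S_l$ maps onto the image of $\rho_l$ in the $l$-th
factor, and it maps trivially to the other factors. Hence the image of
$\rho$ is Zariski dense. An irreducible representation of the product is
a tensor product of irreducible representations of the factors, so $\rho$
is of geometric origin by the K\"unneth formula.\qed

\begin{rem*}
(i) The theorem of \cite{Fa} is used only for assertion (iv) of Theorem
\ref{main} and for the corollaries.

(ii) By Lemma \ref{open}, the triples come in families. In types $G_2$,
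$F_4$, $E_6$, $E_7$ and $E_8$, with the classes of $g_0$ and $g_1$ fixed,
the class of $g_\infty$ ranges over the torsion points of an open subset
of a compact torus of dimension $2$, $4$, $6$, $7$ and $7$ respectively.
Each of the ten non-compact exceptional groups of Hodge type thus carries
infinitely many non-isomorphic local systems as in Theorem \ref{main}.
\end{rem*}

\end{document}
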